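\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemm]{Definition}
\def\PP{{\mathbb P}}\def\RR{{\mathbb R}}
\def\cN{{\mathcal N}}\def\cU{{\mathcal U}}\def\cO{{\mathcal O}}\def\cC{{\mathcal C}}
\def\eps{\varepsilon}\def\Sing{\operatorname{Sing}}\def\sv{\operatorname{sv}}
\def\mm{{\mathfrak m}}\def\wh{\widehat}

\title{Star vector fields in every dimension are multi-singular hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bonatti and da Luz proved that an open and dense set of star vector fields is multi-singular hyperbolic, and asked whether all of them are. Bohorquez, da Luz and Jaque treated dimension three. We answer the question affirmatively in every dimension, with no additional hypothesis. The main step shows that periodic orbits of different indices, for vector fields converging to a star vector field, cannot accumulate at a common point. We also prove that generic star flows have no singular aperiodic classes. With a theorem of Pacifico, Yang and Yang, this shows that they have finitely many chain recurrence classes.
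\end{abstract}

\section{Introduction}

The star condition arose in the work of Liao and Ma\~n\'e on the stability conjecture. A vector field is \emph{star} if all singularities and periodic orbits of all $C^1$-close vector fields are hyperbolic. In the absence of singularities, Gan and Wen \cite{GW} showed that this forces Axiom A and the no-cycle condition. The geometric Lorenz attractor shows that singular flows need a weaker conclusion, and Morales, Pacifico and Pujals \cite{MPP} introduced singular hyperbolicity to describe it.

Zhu, Gan and Wen \cite{ZGW} conjectured that a star flow has finitely many chain recurrence classes, all singular hyperbolic. Shi, Gan and Wen \cite{SGW} obtained singular hyperbolicity for generic star flows, on classes whose singularities have a common stable dimension. That restriction is necessary \cite{BaMo}, even generically \cite{dL}. Bonatti and da Luz \cite{BdL} then defined multi-singular hyperbolicity, which implies the star condition, and proved it for an open and dense set of star flows. They left the following problem, which is repeated in \cite{CdLYZ}.

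\vskip 2mm
\emph{Question. Is every star vector field multi-singular hyperbolic?}
\vskip 2mm

Bohorquez, da Luz and Jaque \cite{BdLJ} reduced it to \emph{homogeneity}: near each class, the critical elements of all nearby vector fields should have one periodic index. They deduced a positive answer in dimension three, and for robustly chain transitive classes. Our first result answers the question in full.

\begin{theorem}\label{T1}
A $C^1$ vector field on a closed manifold is star if and only if it is multi-singular hyperbolic.
\end{theorem}

The second result removes the generic hypothesis of \cite{SGW} and the restriction on the dimension in \cite{BdLJ}.

\begin{theorem}\label{T2}
Let $\cC$ be a nontrivial chain recurrence class of a star vector field, containing singularities. Then $\cC$ is singular hyperbolic if and only if its singularities have the same stable dimension. This holds whenever $\cC$ is Lyapunov stable.
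\end{theorem}

The last result is the generic form of the finiteness conjecture. Pacifico, Yang and Yang \cite{PYY} reduced it to excluding nontrivial classes all of whose ergodic measures sit on singularities. We exclude them.

\begin{theorem}\label{T3}
A $C^1$-generic star vector field has finitely many chain recurrence classes. Each of them is a singularity or contains a periodic orbit.
\end{theorem}

Two obstacles stand in the way of homogeneity. Without genericity, creating one connection may destroy another. Moreover, shadowing fails in the presence of singularities \cite{WW}. We alternate two operations on a periodic orbit, both preserving its index and a marked arc. Shadowing in a metric rescaled by the speed makes the period short compared with the depth to which the orbit approaches the singularities. A short orbit has few deep passages, so a surgery at the singularities can halve this depth. In the end the orbit is too short to carry an arc of the wrong index.

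Several ingredients are classical. Induction on the index, and the closing of strings between hyperbolic times, come from Liao \cite{L2} and Ma\~n\'e \cite{M2}. The weights in our shadowing lemma follow Gan \cite{G}, and the rescaled sections are Liao's (see \cite{GY}). Ma\~n\'e \cite{M3} used gaps between the depths of returns to create connections. The correction terms $U_j$ below are a version of the cocycles of \cite{BdL}.

Section~\ref{S2} contains the definitions and the results that we quote. Sections~\ref{S3} and~\ref{S4} construct the two operations, and Section~\ref{S5} proves homogeneity. Theorems~\ref{T1} and~\ref{T2} follow in Section~\ref{S6}, and Theorem~\ref{T3} in Section~\ref{S7}.

\section{Basic definitions and known results}\label{S2}

Let $M$ be a closed Riemannian manifold of dimension $d\ge2$; the case $d=1$ is trivial. Vector fields carry the $C^1$ topology. The flow of $Y$ is $\varphi^t_Y$, and we omit the subscript for the field called $X$. A \emph{critical element} is a singularity or a periodic orbit. A chain recurrence class is \emph{trivial} if it is a single critical element. The \emph{index} of a hyperbolic periodic orbit is the dimension of its stable normal bundle. An ergodic measure is \emph{regular} if it is not supported on a singularity.

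The tangent flow acts on the projective bundle $\PP M$ and on the spaces $\cN_L=T_xM/L\simeq L^\perp$, for $L\in\PP T_xM$. The latter action $\psi^t$ is the \emph{extended linear Poincar\'e flow} \cite{LGW}. Put
$$\rho^t(L)=\|D\varphi^t|_L\|,\qquad \psi^t_*=\psi^t/\rho^t .$$
We identify a regular point $x$ with the line $\RR X(x)$, and write $\mm(S)=\|S^{-1}\|^{-1}$. An invariant splitting $E\oplus F$ is \emph{dominated} if $\|\psi^t|_E\|/\mm(\psi^t|_F)$ decays exponentially, uniformly in the base point. Zero bundles are allowed throughout, and conditions on them are void.

\begin{defi}
Let $\sigma$ be a hyperbolic saddle singularity with Lyapunov exponents $\lambda_1\le\dots\le\lambda_s<0<\lambda_{s+1}\le\dots\le\lambda_d$. Put $\lambda_0=-\infty$, $\lambda_{d+1}=+\infty$ and $\sv(\sigma)=\lambda_s+\lambda_{s+1}$. We call $\sigma$ \emph{Lorenz-like} in the following two cases.
\begin{itemize}
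\item $\sv(\sigma)>0$ and $\lambda_{s-1}<\lambda_s$. Then $k(\sigma)=s-1$, and $W^e(\sigma)$ is the strong stable manifold associated with $\lambda_1,\dots,\lambda_{s-1}$.
\item $\sv(\sigma)<0$ and $\lambda_{s+1}<\lambda_{s+2}$. Then $k(\sigma)=s$, and $W^e(\sigma)$ is the strong unstable manifold associated with $\lambda_{s+2},\dots,\lambda_d$.
\end{itemize}
The number $k(\sigma)$ is the \emph{periodic index}. The \emph{center space} $E^c_\sigma$ is the invariant space of the remaining exponents.
\end{defi}

\begin{defi}\label{msh}
A compact invariant set $\Lambda$ is \emph{multi-singular hyperbolic} of index $i$ if:
\begin{enumerate}
\item over $\Lambda\setminus\Sing(X)$ there is a dominated splitting $\cN=E\oplus F$ with $\dim E=i$;
\item there are $c,T>0$ and a compact isolating neighborhood $V$ of $\Lambda\cap\Sing(X)$ such that $\|\psi^t|_{E(x)}\|<e^{-ct}$ and $\mm(\psi^t|_{F(x)})>e^{ct}$ whenever $t>T$ and $x,\varphi^t(x)\in\Lambda\setminus V$;
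\item every singularity $\sigma\in\Lambda$ is Lorenz-like, with $k(\sigma)=i$ and $W^e(\sigma)\cap\Lambda=\{\sigma\}$.
\end{enumerate}
A vector field is multi-singular hyperbolic if its chain recurrent set is a finite disjoint union of such sets and of hyperbolic singularities.
\end{defi}

This is the definition of \cite{CdLYZ}, as formulated in \cite{PYYZ}. On nontrivial chain recurrence classes it agrees with that of \cite{BdL}, by \cite[Theorems D and E]{CdLYZ}. A set is \emph{singular hyperbolic} if, for $X$ or $-X$, the tangent flow has a dominated splitting whose first bundle is uniformly contracted and whose second bundle has uniform expansion of the area of $2$-planes.

We use the following five results.

\begin{lemm}[Liao \cite{L1}; see \cite{SGW}]\label{liao}
If $X$ is star, there are $\eta_0,T_0>0$ with the following property. Let $x$ be a periodic point of period $\pi\ge T_0$ of a field $Y$ near $X$, with hyperbolic splitting $N^s\oplus N^u$. Then $\|\psi^t_Y|_{N^s(x)}\|\le e^{-2\eta_0t}\,\mm(\psi_Y^t|_{N^u(x)})$ for $t\ge T_0$. With $x_n=\varphi_Y^{nT_0}(x)$,
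$$\prod_{n=0}^{[\pi/T_0]-1}\|\psi_Y^{T_0}|_{N^s(x_n)}\|\le e^{-\eta_0\pi},\qquad
\prod_{n=0}^{[\pi/T_0]-1}\mm(\psi_Y^{T_0}|_{N^u(x_n)})\ge e^{\eta_0\pi}.$$
\end{lemm}

\begin{lemm}[{\cite[Theorem 3.6]{SGW}}]\label{lorenz}
For every star field, each singularity $\sigma$ in a nontrivial class $\cC$ is Lorenz-like, and $W^e(\sigma)\cap\cC=\{\sigma\}$.
\end{lemm}

\begin{lemm}[Ergodic closing lemma \cite{M1,W1}]\label{ecl}
Every regular ergodic measure of $X$ is a weak$^*$ limit of invariant measures on periodic orbits of fields $Y_n\to X$.
\end{lemm}

\begin{lemm}[Uniform connecting lemma \cite{WX,W2}; see \cite{GW}]\label{conn}
Let $z$ be neither singular nor periodic for $X$, and let $\cU$ be a neighborhood of $X$. There is $T>0$ such that, for all neighborhoods $\Delta$ of $\varphi^{[0,T]}(z)$ and $O$ of $z$, there are neighborhoods $O'$ of $z$ and $\cU'$ of $X$ with the following property. Suppose that $Y\in\cU'$, that $p,q\notin\Delta$, and that the forward $Y$-orbit of $p$ and the backward $Y$-orbit of $q$ meet $O'$. Then some $Z\in\cU$, equal to $Y$ outside $\Delta$, has an orbit going from $p$ to $q$ through $O$.
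\end{lemm}

\begin{lemm}[\cite{BC}; see {\cite[Section 2.2]{SGW}} for flows]\label{bc}
Every regular chain recurrent point of a star field $X$ is periodic for some fields arbitrarily close to $X$.
\end{lemm}

\section{Indices and passages near singularities}\label{S3}

Fix a star field $X$. For $0\le j\le d-1$, let $P_j$ be the set of limits of periodic points of index $j$ of fields $Y_n\to X$. Put $P=\bigcup P_j$. These sets are compact and invariant, and their points are chain recurrent. Sections \ref{S3}--\ref{S5} prove the following form of homogeneity.

\begin{theorem}\label{T4}
The sets $P_0,\dots,P_{d-1}$ are pairwise disjoint, and every singularity $\sigma\in P_j$ has $k(\sigma)=j$.
\end{theorem}

Let $\cU_\eps$ be the set of fields that are $\eps$-close to $X$ and have the same zeros; $\eps$ is always small. Such fields suffice to define $P_j$, because diffeomorphisms close to the identity move the zeros back.

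Give $M^*=M\setminus\Sing(X)$ the length element $|dx|/|X(x)|$, with distance $d_*$. Let $\wh M$ be the closure of $M^*$ in $\PP M$. The inclusion $M^*\to\wh M$ is $d_*$-Lipschitz. Since $|Y-X|\le C\eps|X|$ on $\cU_\eps$, the flows $\varphi^t_Y$ are uniformly $d_*$-Lipschitz for bounded $t$, and converge uniformly in $d_*$ to $\varphi^t$ as $\eps\to0$.

An \emph{arc} $J$ is the restriction of a regular orbit to a compact time interval, of length $|J|$. Integrals and means over arcs are taken with respect to time. The letter $C$ denotes varying constants, independent of the arcs, of the nearby fields, and of the parameters $N,R,D,\delta$ used below.

\begin{lemm}\label{cone}
Let $x_n\to\sigma\in\Sing(X)$ be regular chain recurrent points of fields $Y_n\in\cU_{1/n}$. Then the class of $\sigma$ is nontrivial, and every limit of $x_n$ in $\wh M$ lies in $\PP E^c_\sigma$.
\end{lemm}
\begin{proof}
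Limits of chain recurrent points of $Y_n$ are chain recurrent for $X$. Applying this to the points where the orbits of $x_n$ leave a small ball gives the first claim. Suppose that $\sv(\sigma)>0$ and the second claim fails. Then a subsequence of $x_n$ lies in a fixed closed cone around the strong stable space that meets $E^c_\sigma$ only at $0$. In a small ball, backward $Y_n$-orbits remain in this cone and move away from $\sigma$. Their exit points accumulate on a chain recurrent point whose forward orbit stays in the cone. That point is in $W^e(\sigma)\setminus\{\sigma\}$, contrary to Lemma~\ref{lorenz}. For $\sv(\sigma)<0$, reverse time.
\end{proof}

Define $\wh P_i$ like $P_i$, but with limits taken in $\wh M$. Put
$$\wh H_i=\wh P_i\cup\bigcup_{\sigma\in P\cap\Sing(X),\ k(\sigma)=i}\PP E^c_\sigma ,$$
and let $H_i$ be its projection to $M$. Over $\wh H_i$ there is a dominated splitting $E\oplus F$ with $\dim E=i$. On $\wh P_i$ it comes from Lemma~\ref{liao}; the orbits of period less than $T_0$ cause no difficulty, being continuations of finitely many hyperbolic orbits of $X$. On $\PP E^c_\sigma$ its bundles are $E^c_\sigma/L$ and the image of $T_\sigma W^e(\sigma)$. The splittings agree on overlaps by uniqueness.

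We first construct functions whose means detect the index.

\begin{lemm}\label{fun}
There are $\eta>0$, continuous functions $\alpha_j,f_j$ on $\wh M$, and $d_*$-Lipschitz $C^1$ functions $U_j\ge0$ on $M^*$, for $0\le j\le d$, such that $\alpha_j=f_j+XU_j$ and the following hold for small $\eps$.
\begin{enumerate}
\item[(a)] On a periodic orbit of index $i$ of a field in $\cU_\eps$, the means of $\alpha_j$ and $f_j$ are at most $-9\eta$ if $j\le i$, and at least $9\eta$ if $j>i$.
\item[(b)] For a singularity $\sigma\in P$, on $\PP E^c_\sigma$ we have $f_j\le-10\eta$ if $j\le k(\sigma)$, and $f_j\ge10\eta$ if $j>k(\sigma)$.
\item[(c)] One of $U_{k(\sigma)}$, $U_{k(\sigma)+1}$ vanishes near $\sigma$.
\item[(d)] On $\wh H_i$ we have $\alpha_{i+1}-\alpha_i\ge10\eta$. Along its orbits, for all large $t$,
$$\log\|\psi_*^t|_E\|\le\int_0^t(\alpha_i+\eta),\qquad \log\mm(\psi_*^t|_F)\ge\int_0^t(\alpha_{i+1}-\eta).$$
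\end{enumerate}
\end{lemm}
\begin{proof}
Let $T$ be a large multiple of $T_0$. Let $e^{T\alpha_1}\le\dots\le e^{T\alpha_{d-1}}$ be the singular values of $\psi_*^T$. Take for $\alpha_0<0<\alpha_d$ constants of sufficiently large modulus. Put
$$u(x)=-\frac1T\int_0^T\log|X(\varphi^tx)|\,dt,\qquad r=-Xu=\frac1T\log\rho^T .$$
Then $u$ is $d_*$-Lipschitz and $r$ is continuous on $\wh M$. Choose a smooth $\chi_j\ge0$, supported where $u>0$ or $X=0$, as follows. It equals $1$ near those $\sigma\in P$ for which either $\sv(\sigma)>0$ and $j>k(\sigma)$, or $\sv(\sigma)<0$ and $j\le k(\sigma)$. It equals $0$ near the other singularities. Put $U_j=2\chi_ju$ and $f_j=\alpha_j-XU_j$. This gives (c).

On $\wh H_i$ the angle between $E$ and $F$ is bounded below. Hence
$$T\alpha_i=\log\|\psi_*^T|_E\|+O(1),\qquad T\alpha_{i+1}=\log\mm(\psi_*^T|_F)+O(1)$$
for nonzero bundles. Domination and subadditivity give (d), if $\eta$ is small and then $T$ is large.

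On $\PP E^c_\sigma$, the product $\rho^T\psi^T$ measures the area expansion of planes containing $L$. With $k=k(\sigma)$, and up to errors tending to $0$ as $T\to\infty$, we therefore have
$$\begin{array}{lll}
\alpha_k\le\lambda_{s-1}-\lambda_s,&\alpha_{k+1}+2r\ge\sv(\sigma)&\text{if }\sv(\sigma)>0,\\
\alpha_k+2r\le\sv(\sigma),&\alpha_{k+1}\ge\lambda_{s+2}-\lambda_{s+1}&\text{if }\sv(\sigma)<0,
\end{array}$$
omitting the bounds on $\alpha_0$ and $\alpha_d$. Since $\alpha_j$ increases with $j$, (b) follows.

Integrate the logarithm of Liao's product inequality over the periodic orbit and use subadditivity. The mean of $\frac1T\log\|\psi^T_Y|_{N^s}\|$ is then at most $-\eta_0$, after decreasing $\eta_0$ to include the short orbits. The mean of $\log\rho^T_Y$ is zero, and the $i$-th singular value of $\psi^T_Y$ is at most its norm on $N^s$. The symmetric statements hold for $N^u$. For small $\eta$ and $\eps$, this proves (a) for $\alpha_j$, even with $10\eta$. Finally, for small $\eps$, every arc $J$ from $x$ to $y$ of a field in $\cU_\eps$ satisfies
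\begin{equation}\label{cob}
\Big|\int_J(\alpha_j-f_j)-U_j(y)+U_j(x)\Big|\le\eta|J| .
\end{equation}
This gives (a) for $f_j$.
\end{proof}

By Lemma~\ref{ecl}, a regular ergodic measure satisfies the inequalities of (a) for a unique $i$, which we call its \emph{index}. The index of the Dirac mass at $\sigma\in P$ is $k(\sigma)$. In both cases, \emph{a measure of index $i$ is supported in $H_i$}.

At each singularity $\sigma$ choose a chart in which $\sigma=0$ and $A=DX(0)$ has orthogonal stable and unstable spaces, on which $\langle Av,v\rangle$ is negative and positive definite, respectively. Put $\|x\|=\max(|x^s|,|x^u|)$. For a small $r_0$, define the \emph{boxes} $B_N(\sigma)=\{\|x\|\le r_0e^{-N}\}$. The \emph{depth} is $h(x)=\log(r_0/\|x\|)$ in $B_0(\sigma)$, and $h=0$ outside these boxes. It is $d_*$-Lipschitz, and $U_j\le C(1+h)$. The depth $h(J)$ of an arc is the maximum of $h$ on it.

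Take $r_0$ so small that $B_0(\sigma)$ misses every $H_j$ not containing $\sigma$. We also require that, over $B_0(\sigma)$, the inequalities (b) hold with $9\eta$ in a neighborhood of $\bigcup\wh H_j$. In particular they hold there along periodic orbits of fields in $\cU_\eps$.

A \emph{passage} of an arc is a maximal subarc in some $B_0(\sigma)$. Along it $Q=|x^u|^2-|x^s|^2$ increases, while $h$ strictly increases for $Q<0$ and strictly decreases for $Q>0$. We record two counting facts.

\begin{itemize}
\item \emph{Cells.} The ends of $M^*$ are bi-Lipschitz to cylinders. So, for $\delta\le1$, $M^*$ has a partition into cells of $d_*$-diameter at most $\delta$, of which at most $C\delta^{-d}D$ meet $\{h\le D\}$, for each $D\ge1$.
\item \emph{Gaps.} An arc of duration at most $R^{3/2}$ has $O(R^{1/2})$ passages of depth at least $R/2$. So, given $g$ and a bounded number of such arcs, for large $R$ there is $N\in[R/2,R-g)$ such that none of their passages has depth in $[N,N+g]$.
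\end{itemize}

\begin{lemm}\label{surg}
Given $\eps$, there are $\eps'\in(0,\eps)$ and $g,N_0,\ell_0$ with the following property. Let $Y\in\cU_{\eps'}$, $N\ge N_0$ and $p,q\in\partial B_N(\sigma)$. Suppose that the forward orbit of $p$ and the backward orbit of $q$ reach depth $N+g$ before leaving $B_N(\sigma)$. Then there is a continuous family $Z_\ell\in\cU_\eps$, $\ell\ge\ell_0$, equal to $Y$ outside $B_N(\sigma)$, such that the $Z_\ell$-orbit of $p$ reaches $q$ at time $\ell$ inside $B_N(\sigma)$. There is also such a field $Z_\infty$ for which $p$ and $q$ lie on the local stable and unstable manifolds of $\sigma$.
\end{lemm}
\begin{proof}
Write $o(1)$ for quantities that are small when $\eps'$ is small and $g,N_0,\ell_0$ are large. Rescale $B_N(\sigma)$ to the unit box $B$. Then $Y-A=o(1)$ in $C^1(B)$, so $p^u$ and $q^s$ are $o(1)$. It suffices to make perturbations that are $o(1)$ in $C^1(B)$ and vanish at $0$ and near $\partial B$.

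First perturb $Y$ to a field $Y'$ equal to $A$ on $\frac34B$. For a fixed $t_0$, the points $p_1=\varphi_{Y'}^{t_0}(p)$ and $q_1=\varphi_{Y'}^{-t_0}(q)$ lie in $\frac14B$, and $p_1^u,q_1^s=o(1)$. Let $\beta$ be a smooth function equal to $1$ near $0$ and to $0$ on $[1,\infty)$. For $l=\ell-2t_0$ and $0\le t\le l$, put
\begin{align*}
x(t)&=e^{tA}p_1^s+e^{(t-l)A}q_1^u,\\
\zeta(t)&=x(t)+\beta(t)e^{tA}(p_1-x(0))+\beta(l-t)e^{(t-l)A}(q_1-x(l)).
\end{align*}
The curve $\zeta$ joins $p_1$ to $q_1$ in $\frac12B$, and $Q\circ\zeta$ is strictly increasing. The error $\dot\zeta-A\zeta$ is $C^1$-small, vanishes near both endpoints, and is supported in the first and last unit intervals. On those intervals $Q\circ\zeta$ and its derivative are bounded away from $0$. Hence the error equals $\Omega(Q(\zeta))$, where $\Omega:\RR\to\RR^d$ is $C^1$-small and vanishes near $0$ and outside $[Q(p_1),Q(q_1)]$.

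Take $Z_\ell=Y'+\chi\cdot\Omega\circ Q$, where $\chi$ is a fixed cutoff equal to $1$ on $\frac12B$. Since $Q$ increases, the arcs from $p$ to $p_1$ and from $q_1$ to $q$ are unchanged. For $Z_\infty$, treat each end separately and omit the terms involving the other end.
\end{proof}

Given $\eps$ and this $\eps'$, call $Z\in\cU_\eps$ \emph{$R$-clean} if it agrees on $\{h\le R\}$ with a field in $\cU_{\eps'}$. Each new surgery will start from that field, so the sizes of successive surgeries do not add up.

\begin{lemm}\label{key}
Let $R$ be large and $Z$ be $R$-clean. Let $J$ be an arc of a periodic orbit of $Z$, with both endpoints in $B_R(\sigma)$ and $|J|\le R^{3/2}$.
\begin{enumerate}
\item[(a)] $\int_Jf_j\le-8\eta|J|$ for $j\le k(\sigma)$, and $\int_Jf_j\ge8\eta|J|$ for $j>k(\sigma)$. In particular, if $J$ is a full period, the orbit has index $k(\sigma)$.
\item[(b)] Each subarc of $J$ of depth less than $R/2$ lies on a periodic orbit of an $R/2$-clean field, with index $k(\sigma)$ and depth at most $2R$.
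\end{enumerate}
\end{lemm}
\begin{proof}
Choose a gap $[N,N+g]$ for $J$, and remove from $J$ the interiors of all boxes $B_N(v)$, $v\in\Sing(X)$. The remaining arcs, which we call \emph{edges}, form a closed walk from $\sigma$ in a directed graph whose vertices are singularities. Each edge lasts at least $N/C$. Partition the walk into simple cycles.

A simple cycle has one incoming and one outgoing edge at each of its vertices $v$. Apply Lemma~\ref{surg} at each vertex to the field $Y\in\cU_{\eps'}$ that agrees with $Z$ on $\{h\le R\}$. We get a continuous family of periodic orbits of fields in $\cU_\eps$, with parameters $\ell_v\ge\ell_0$. They are all hyperbolic, so their index is constant. Let one $\ell_v$ tend to infinity. The signs of the $f_j$ in the box and Lemma~\ref{fun}(a) show that this index is $k(v)$. The walk is connected, so $k(v)=k(\sigma)$ at all its vertices.

Now take every $\ell_v=\ell_0$. The resulting orbits have depth at most $N+C\ell_0\le2R$, which proves (b). Their edges occupy a proportion $1-O(1/N)$ of their period. By Lemma~\ref{fun}(a), the inequalities of (a) therefore hold over the union of the edges. On the rest of $J$ they hold pointwise.
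\end{proof}

\section{Shadowing and short orbits}\label{S4}

In this section $i$ is fixed and we assume
\begin{itemize}
\item[(H)] every ergodic measure on $H_i$ has index at most $i$.
\end{itemize}
We write (H$'$) for the stronger statement that they all have index $i$.

By (H), $\int f_{i+1}\,d\mu\ge9\eta$ for every invariant probability $\mu$ on $\wh H_i$. By compactness there is $\tau\ge1$ such that $f_{i+1}$ has mean greater than $8\eta$ on all orbit segments in $\wh H_i$ of duration at least $\tau$. We take $\tau$ so that Lemma~\ref{fun}(d) holds for $t\ge\tau$. Under (H$'$) we also require that $f_i$ have mean less than $-8\eta$ on these segments.

Choose a small open neighborhood $\cO$ of $\wh H_i$ in $\wh M$, and then a small $\eps$. The bounds on the means persist for arcs in $\cO$ of fields in $\cU_\eps$. We may assume that $\alpha_{i+1}-\alpha_i\ge6\eta$ on $\cO$, that the signs of the $f_j$ in the boxes hold on $\cO$, and that $\cO$ misses the boxes of singularities outside $H_i$. All periodic orbits of index $i$ of fields in $\cU_\eps$ lie in $\cO$.

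A \emph{sampled arc} is an arc in $\cO$ of a field $Y\in\cU_\eps$, divided into steps of duration in $[\tau,2\tau]$ by points $x_n$ at times $t_n$. We also allow a periodic orbit of index $i$, sampled periodically with $n\in\mathbb Z$. Put
$$a_n=\int_{t_0}^{t_n}(\alpha_i+3\eta),\qquad b_n=\int_{t_0}^{t_n}(\alpha_{i+1}-3\eta).$$
The sequence $b_n-a_n$ is nondecreasing. For $m<n$, \eqref{cob} gives
\begin{align}
b_n-b_m&\ge4\eta(t_n-t_m)+U_{i+1}(x_n)-U_{i+1}(x_m),\label{bgrow}\\
a_n-a_m&\le-4\eta(t_n-t_m)+U_i(x_n)-U_i(x_m)\qquad\text{under (H$'$)}.\label{adecay}
\end{align}

Call $n$ \emph{forward} if $a_n\ge a_l$ for all $l\ge n$, \emph{backward} if $b_n\ge b_l$ for all $l\le n$, and a \emph{cut} if it is both. The first forward index $n\ge m$ is the first maximizer of $a_l$ over $l\ge m$. If $m$ is backward, this $n$ is a cut, since $b-a$ is nondecreasing. Thus cuts exist; in the periodic case we use that $a_n$ and $b_{-n}$ tend to $-\infty$ as $n\to+\infty$. The arcs between consecutive cuts are \emph{blocks}. A finite sampled arc also has a \emph{head} before its first cut and a \emph{tail} after its last cut.

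The next estimate says that $a$ barely decreases along a block, up to a term that telescopes.

\begin{lemm}\label{block}
There is a constant $C_1$ such that, for every block $J$ from $x_m$ to $x_n$, the number
$$c(J)=a_m-a_n-C_1\big(U_{i+1}(x_m)-U_{i+1}(x_n)\big)$$
satisfies $c(J)\le C|J|$ and $c(J)\le C(1+h(x_n))$. Moreover $c(J)\le C$, unless $x_n$ lies in the box of a singularity with $k(\sigma)<i$.
\end{lemm}
\begin{proof}
The first bound holds because $U=U_{i+1}$ is Lipschitz. Let $m'$ be the first backward index after $m$. Then $n$ is the first forward index with $n\ge m'$, so $a_n\ge a_{m'}$. Also $b_{m'-1}\le b_m$, so $b_{m'}-b_m\le C$. By \eqref{bgrow}, for a suitable $C_1>0$,
$$a_m-a_n\le a_m-a_{m'}\le C(t_{m'}-t_m)\le C+C_1\big(U(x_m)-U(x_{m'})\big).$$
If $n=m'$, then $c(J)\le C$. Otherwise $c(J)\le C+C_1U(x_n)$ and $a_n>a_{n-1}$. Suppose that $U(x_n)$ is large. Then the last step lies deep in the box of a singularity $\sigma$ near which $U_{i+1}$ does not vanish. If $k(\sigma)=i$, Lemma~\ref{fun}(c) gives $\alpha_i=f_i\le-9\eta$ along that step, contrary to $a_n>a_{n-1}$. By (H), $k(\sigma)<i$.
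\end{proof}

An arc $J'$ is a \emph{$\delta$-copy} of $J$ if there is a piecewise affine time change $\theta$ between them with $|\log\theta'|\le\delta$ and $d_*(J(t),J'(\theta(t)))\le\delta$. These errors add under repeated copying. Fix $\delta_1>0$ so that a $\delta_1$-copy changes $h$ by at most $1$, durations by at most a factor $2$, and the mean of $\alpha_i$ over any set of times by at most $\eta$.

At a regular point $x\in\cO$ we use the rescaled section $v\mapsto\exp_x(|X(x)|v)$, for small $v\perp X(x)$. We transport to $X(x)^\perp$ the splitting $E\oplus F$ of a nearby point of $\wh H_i$, and use the norm $\max(|v^E|,|v^F|)$. Consider a step from $x_n$ to $x_{n+1}$, and the holonomy $G_n$ of any field in $\cU_\eps$ from the section at $x_n$ to the section at a point of $\cO$ within $\delta_0$ of $x_{n+1}$. Its derivative is the rescaled tangent flow followed by projection along the field. It is therefore uniformly close to $\psi_*^{t_{n+1}-t_n}$ at the nearby point of $\wh H_i$. By Lemma~\ref{fun}(d) and continuity of the splitting, on a ball of fixed radius we have
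\begin{equation}\label{local}
\begin{gathered}
G_n(v)=G_n(0)+S_nv+\xi_n(v),\qquad \xi_n(0)=0,\quad\operatorname{Lip}\xi_n\le\kappa,\\
\|S_n|_E\|\le e^{a_{n+1}-a_n-\eta\tau},\qquad \mm(S_n|_F)\ge e^{b_{n+1}-b_n+\eta\tau},
\end{gathered}
\end{equation}
where $S_n$ is linear and preserves the splitting. With $\tau$ fixed, $\kappa$ can be made as small as we wish by shrinking the radius, $\delta_0$, $\cO$ and $\eps$.

\begin{lemm}\label{shadow}
With these choices, there is $K$ with the following property. Let $\delta\le\delta_0$. Consider a finite or infinite sequence of blocks of a sampled $Y$-arc, possibly preceded by the head or followed by the tail. Suppose each piece ends within $d_*$-distance $\delta$ of the start of the next. Then some $Y$-orbit runs through $K\delta$-copies of the pieces in succession.

For a periodic sequence, the orbit closes after one period of the sequence and has index $i$. For a sequence that is eventually periodic in the future or past, it converges in that direction to the corresponding periodic orbit.
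\end{lemm}
\begin{proof}
On a block $[m,n]$ put $w_l=\max(a_l-a_m,\,b_l-b_n)$. On the head use only the second term, and on the tail only the first. Then $w_l\le0$, $w$ vanishes at the cuts, and
$$a_{l+1}-a_l\le w_{l+1}-w_l\le b_{l+1}-b_l .$$
Number all the steps consecutively, and set $\widetilde G_l(v)=e^{-w_{l+1}}G_l(e^{w_l}v)$. The linear parts contract $E$ by $e^{-\eta\tau}$ and expand $F$ by $e^{\eta\tau}$. The remainders are $C\kappa$-Lipschitz. Jumps occur only where $w=0$, so $|\widetilde G_l(0)|\le C\delta$.

Solve the $E$-component of $v_{l+1}=\widetilde G_l(v_l)$ forward and the $F$-component backward, with zero data at finite ends. For small $\kappa$ and $\delta_0$, this is a contraction on a ball of bounded sequences. Its fixed point satisfies $|v_l|\le C\delta$. The points $e^{w_l}v_l$ lie on one orbit, whose transition times differ from the given ones by $O(\delta)$. Uniqueness gives periodicity. The uniform hyperbolicity of $(\widetilde G_l)$ gives the index, and shows that two small solutions on a half-line are asymptotic.
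\end{proof}

We assume $K\delta_0\le\delta_1/3$. The number $\eps$, and hence the meaning of ``clean'', is now fixed.

Call an arc \emph{rising} if $\int(\alpha_i+3\eta)>0$ over each of its nondegenerate final subarcs. A point is a rising arc. A rising arc on a periodic orbit of index $i$ is shorter than the period.

\begin{lemm}\label{short}
Let $D$ be large and $\delta\le\delta_0$. Let $I$ be a rising arc on a periodic orbit of index $i$ and depth at most $D$ of a $D/8$-clean field. Then a $K\delta$-copy of $I$ lies on a periodic orbit of the same field, of index $i$ and period at most $C\delta^{-d}D^{7/5}$. If all singularities in $H_i$ have $k(\sigma)=i$, the period is at most $C\delta^{-d}D$.
\end{lemm}
\begin{proof}
We may assume that the period exceeds $\tau$. Sample the orbit so that $I$ ends at a sample point. No earlier sample index in $I$ is forward, so $I$ lies in one block. The blocks form a closed walk on the cells of size $\delta$. Choose a simple cycle containing the block of $I$, and let $\ell$ be its total duration. It has at most $C\delta^{-d}D$ blocks, ending in distinct cells.

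Lemma~\ref{shadow} gives a periodic orbit $\gamma$ of index $i$ and period at most $2\ell$. By Lemma~\ref{fun}(a), the mean of $\alpha_i$ over the chosen blocks is at most $-8\eta$. The $U_{i+1}$ terms telescope, with error $O(\delta)$ at each jump. Hence
\begin{equation}\label{cost}
5\eta\ell\le\sum(a_m-a_n)\le C\delta^{-d}D+\sum c(J).
\end{equation}
By Lemma~\ref{block}, this proves the last assertion. It remains to bound the contribution of blocks ending in the box of a given $\sigma$ with $k(\sigma)<i$. Put $R=D^{7/10}$. Those ending at depth at most $R+1$ contribute at most $C\delta^{-d}R^2$.

For the others, divide the time of the cycle into at most $1+2\ell R^{-3/2}$ intervals of length at most $R^{3/2}/2$. In one interval, take the first and last endpoints of such blocks. Let $J'\subset\gamma$ be the copy of the part of the cycle between them. Each block has $\alpha_i$-mean at most $-3\eta$, so $\int_{J'}\alpha_i\le0$. On the other hand, Lemma~\ref{key}(a) gives $\int_{J'}f_i\ge8\eta|J'|$. By \eqref{cob}, $|J'|\le CD$. So the blocks in question that end in this interval contribute at most $CD$: use $c(J)\le CD$ for the first and $c(J)\le C|J|$ for the rest.

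Now \eqref{cost} gives
$$5\eta\ell\le C\delta^{-d}(D+R^2)+CD(1+\ell R^{-3/2}).$$
Since $DR^{-3/2}=D^{-1/20}$, the term containing $\ell$ on the right is absorbed for large $D$.
\end{proof}

\begin{lemm}\label{arcs}
Assume (H$'$). Let $J\subset\cO$ be an arc of $Y\in\cU_\eps$, of depth at most $D$, where $D\ge1$. Let $\delta\le\delta_0$.
\begin{enumerate}
\item[(a)] Some $Y$-arc of duration at most $C\delta^{-d}D$ has endpoints within $K\delta$ of those of $J$.
\item[(b)] If $|J|>C\delta^{-d}D$, then $Y$ has a periodic orbit of index $i$ whose stable manifold passes within $K\delta$ of the start of $J$, and whose unstable manifold passes within $K\delta$ of its end.
\end{enumerate}
\end{lemm}
\begin{proof}
We may assume $|J|\ge\tau$ and sample $J$. The total change of $a$ along the head is nonnegative. The tail has no backward index after its start, so the total change of $b$ along it is nonpositive. By \eqref{bgrow} and \eqref{adecay}, both last at most $CD$.

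By \eqref{adecay} and Lemma~\ref{block}, a block from $x_m$ to $x_n$ lasts at most $C+\Phi(x_m)-\Phi(x_n)$, where $\Phi=(C_1U_{i+1}-U_i)/(4\eta)$. Thus a sequence as in Lemma~\ref{shadow} with $q$ blocks lasts at most $C(q+D)$.

For (a), follow $J$, but on reaching a cut jump to the last cut in the same cell. This uses at most $C\delta^{-d}D$ blocks, and we shadow the result. In (b), two cuts lie in the same cell. Repeat the portion between them forever, in the future or in the past, and apply Lemma~\ref{shadow}.
\end{proof}

\section{Homogeneity of star flows}\label{S5}

\begin{prop}\label{P1}
(H) implies (H$'$).
\end{prop}
\begin{proof}
Let $I$ be an $X$-arc in $P_i$, possibly a point, with $\int\alpha_i\ge0$ over each final subarc. Every $\delta_1$-copy of $I$ is rising. Put $D=\max\{D_0,32(h(I)+1)\}$, where $D_0$ is a large constant.

\smallskip
\emph{Claim. A $2\delta_1/3$-copy of $I$ lies on a periodic orbit of index $i$ and depth at most $D$ of a $D/8$-clean field.}
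\smallskip

By the definition of $P_i$, a $\delta_1/3$-copy of $I$ lies on a periodic orbit of index $i$ of a field in $\cU_{\eps'}$. This field is clean at every level, and the depth of the orbit is at most $2^pD$ for some $p$.

Suppose that we have an orbit of index $i$ carrying a copy of $I$, of depth at most $D'=2^qD$ with $q\ge1$, for a $D'/8$-clean field. Apply Lemma~\ref{short} with $\delta=(D')^{-1/(20d)}$. The new period is at most
$$C(D')^{29/20}\le(D'/8)^{3/2}.$$
If the new orbit has depth less than $D'/8$, keep it. Otherwise it meets some $B_{D'/8}(\sigma)$, and we apply Lemma~\ref{key} to a full period with $R=D'/8$. Part (a) gives $k(\sigma)=i$. Part (b) applies to the copy of $I$, whose depth is at most $h(I)+1<R/2$. In both cases we have replaced $D'$ by $D'/2$.

The additional copying errors sum to at most $K\sum_{q\ge1}(2^qD_0)^{-1/(20d)}\le\delta_1/3$. In particular the copies remain rising throughout, and the claim follows.

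Let $\sigma\in P_i$ be a singularity. Take for $I$ a point of $P_i$ at depth $R+1$ in its box, with $R$ large. Apply the claim and then Lemma~\ref{short} with $\delta=D^{-1/(20d)}$. We obtain a periodic orbit of index $i$ of an $R$-clean field, which meets $B_R(\sigma)$ and has period at most $CR^{29/20}\le R^{3/2}$. By Lemma~\ref{key}(a), $k(\sigma)=i$. Hence every singularity of $H_i$ has periodic index $i$, and the linear bound of Lemma~\ref{short} is available.

Suppose that a regular ergodic measure $\mu$ on $H_i$ has index less than $i$. For a typical point $x$, the integral $\int_0^t\alpha_i(\varphi^sx)\,ds$ tends to $+\infty$. Also $\frac1t\log|X(\varphi^tx)|$ converges by Birkhoff's theorem, and its limit is $0$ by recurrence. So $I=\varphi^{[0,t]}(x)$ has depth $o(t)$. Let $t\to\infty$ through times at which the integral attains its running maximum. The claim applies with $D=o(t)$. Lemma~\ref{short}, with $\delta=\delta_0$, then gives an orbit of index $i$ and period $o(t)$ carrying a rising arc of duration at least $t/2$. This is impossible.
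\end{proof}

It remains to keep periodic orbits of other indices away from $H_i$. A \emph{broken loop} consists of:
\begin{itemize}
\item fields $Z_n\to X$ with the zeros of $X$, and critical elements $c_n$ of $Z_n$, each of which is a periodic orbit of index $i$ or a singularity in $H_i$;
\item points $z_1,\dots,z_q\notin H_i$, $q\ge1$, neither singular nor periodic for $X$;
\item pieces $J_n^0,\dots,J_n^q$ of $Z_n$-orbits, such that the end of $J_n^{l-1}$ and the start of $J_n^l$ converge to $z_l$. Here $J^0_n$ is a backward half-orbit in $W^u(c_n)$, $J_n^q$ is a forward half-orbit in $W^s(c_n)$, and the other pieces are arcs.
\end{itemize}

\begin{lemm}\label{loop}
Under (H$'$) there is no broken loop.
\end{lemm}
\begin{proof}
Take one with $q$ minimal. We pass to subsequences freely. Suppose $q\ge2$. If points $y_n\in J_n^l$, with $l\ge2$, converge to $\varphi^t(z_1)$ for some $t\ge0$, we can replace $J_n^1,\dots,J_n^l$ by the orbit from $\varphi_{Z_n}^{-t}(y_n)$ through the rest of $J_n^l$. This lowers $q$, so it does not happen.

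Hence, for any $T$, a small neighborhood $\Delta$ of $\varphi^{[0,T]}(z_1)$ misses $c_n$, the singularities, the end of $J_n^1$, and all $J_n^l$ with $l\ge2$, for large $n$. Choose a point of $J_n^0$ whose backward orbit misses $\Delta$. Lemma~\ref{conn} connects it to the end of $J_n^1$. Letting $\cU$ shrink to $X$, we get a broken loop without $z_1$, again a contradiction.

So $q=1$. The same argument now joins $J^0_n$ to a point of $J_n^1$ whose forward orbit misses $\Delta$. We obtain fields $Z_n'\to X$ with homoclinic orbits of $c_n$ through points converging to $z_1$. By the inclination lemma and a local perturbation, a homoclinic orbit can be closed into a periodic orbit of an arbitrarily close field. This orbit follows the homoclinic one and spends an arbitrarily large proportion of its time near $c_n$. By Lemma~\ref{fun}(a),(b), its index is $i$. Thus $z_1\in P_i\subset H_i$, which is false.
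\end{proof}

\begin{prop}\label{P2}
Under (H$'$), $H_i\cap P_j=\emptyset$ for all $j\ne i$.
\end{prop}
\begin{proof}
Otherwise there are periodic orbits $\gamma_n$ of index $j$, of fields $Y_n\in\cU_{1/n}$, whose Hausdorff limit $\Lambda$ meets $H_i$. We construct a broken loop.

By (H$'$) and Lemma~\ref{cone}, the part of $\wh P_j$ over $H_i$ lies in $\wh H_i$. Choose a compact neighborhood $V$ of $H_i$, containing no further singularities, such that the part of $\wh P_j$ over $V$ lies in $\cO$. Then $\gamma_n\cap V\subset\cO$ for large $n$. Periodic orbits in $\cO$ have index $i$, by the signs of the means of $f_i$ and $f_{i+1}$. In particular $\gamma_n\not\subset V$.

Consider a limit $z\in\partial V$ of endpoints of arcs in $\gamma_n\cap V$ whose durations tend to infinity. It is regular and outside $H_i$, and it has a half-orbit in $V\cap\Lambda$. If it were periodic, its orbit would lie in $\cO$ and hence in $P_i$. So such points may serve as the $z_l$ of a broken loop.

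\smallskip
\emph{Case 1: $\Lambda\cap H_i$ contains no singularity.} Then $h$ is uniformly bounded on $\gamma_n\cap V$. Take maximal arcs $J_n\subset\gamma_n\cap V$ through points converging to $H_i$. Their durations tend to infinity. Apply Lemma~\ref{arcs}(b) with $\delta\to0$ slowly. The resulting half-orbits and the complement of $J_n$ in $\gamma_n$ form a broken loop.

\smallskip
\emph{Case 2: $\Lambda\cap H_i$ contains a singularity.} In this case we use only the boxes of singularities in $H_i$. For a large integer $N$ and then large $n$, remove from $\gamma_n$ the interiors of the boxes $B_N$. From the resulting closed walk choose a simple cycle $\Gamma(n,N)$ having an edge not contained in $V$. Divide each such edge at its first exit from $V$ and its last entry into $V$, and call the portion between these points its \emph{middle}.

Record the cyclic list of vertices, which edges leave $V$, and the division points. These data range over a compact space. After passing to a subsequence, they converge as $n\to\infty$ for each $N$, and the limits converge along a subsequence of $N$. We can therefore choose $N_n\to\infty$ and $R_n\ge4N_n$, growing slowly, such that the data of $\Gamma(n,N_n)$ and $\Gamma(n,R_n+1)$ have the same limit.

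In $\Gamma(n,R_n+1)$, replace each middle by the corresponding middle of $\Gamma(n,N_n)$. All other pieces lie in $V$ and have depth at most $R_n+1$. Use Lemma~\ref{arcs}(a), with $\delta=R_n^{-1/(4d)}$, to replace them by arcs of duration at most $R_n^{3/2}$. We now have a cyclic sequence of boundedly many $Y_n$-arcs. Two consecutive arcs either end and start in one box $B_{R_n}$, or end and start near a common limit point in $\partial V$ of the kind considered above.

Choose a gap $[N_n',N_n'+g_n]\subset[R_n/2,R_n)$ for the shortened arcs, with $g_n\to\infty$. The middles miss the boxes $B_{N_n'}$, because $N'_n>N_n$. Removing the interiors of these boxes leaves a closed walk, some of whose edges are broken near $\partial V$. Take a simple cycle containing a broken edge. Apply Lemma~\ref{surg} with $\ell=\infty$ at one vertex and with finite $\ell$ at the others. Since $Y_n\to X$ and $N_n',g_n\to\infty$, the new fields can be taken to converge to $X$. A subsequence is a broken loop.

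\smallskip
Both cases contradict Lemma~\ref{loop}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
We prove (H$'$) for $i=d-1,d-2,\dots,0$. Suppose it holds for all $j>i$. By Proposition~\ref{P2}, $P_i$ is disjoint from these $H_j$, so it carries no measure of index greater than $i$. The set $H_i\setminus P_i$ consists of singularities of periodic index $i$. Thus (H) holds for $i$, and Proposition~\ref{P1} gives (H$'$).

Proposition~\ref{P2} now gives $H_i\cap P_j=\emptyset$ for all $i\ne j$. This proves both assertions, and shows that $H_i=P_i$.
\end{proof}

\section{Consequences of Theorem~\ref{T4}}\label{S6}

\begin{proof}[Proof of Theorem~\ref{T1}]
Multi-singular hyperbolic fields are star by \cite{BdL,CdLYZ}. Conversely, let $X$ be star. By Lemma~\ref{bc} and Theorem~\ref{T4}, its chain recurrent set is the disjoint union of the $P_i$ and finitely many hyperbolic singularities.

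We check Definition~\ref{msh} on $P_i$. The dominated splitting was constructed in Section~\ref{S3}. The third condition follows from Theorem~\ref{T4} and Lemma~\ref{lorenz}. For regular $x\in P_i$ and large $t$, (H$'$) and Lemma~\ref{fun}(d) give
\begin{align*}
\log\|\psi_*^t|_{E(x)}\|&\le-7\eta t+U_i(\varphi^tx)-U_i(x),\\
\log\mm(\psi_*^t|_{F(x)})&\ge7\eta t+U_{i+1}(\varphi^tx)-U_{i+1}(x).
\end{align*}
If $x$ and $\varphi^t(x)$ lie outside a fixed neighborhood of the singularities, the $U$ terms and $\log\rho^t(x)$ are bounded. The second condition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
The class $\cC$ is connected, so it lies in one $P_i$ and is multi-singular hyperbolic. Both invariant manifolds of each of its singularities contain regular points of $\cC$. For such a set, singular hyperbolicity is equivalent to multi-singular hyperbolicity together with equality of the stable dimensions \cite[Theorem C]{CdLYZ}.

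Suppose that $\cC$ is Lyapunov stable. If $i=d-1$, all its singularities have negative saddle value. If $i<d-1$, a singularity of negative saddle value would have a nontrivial $W^e(\sigma)\subset W^u(\sigma)\subset\cC$, which is impossible. In either case the saddle values have one sign, so the stable dimensions agree.
\end{proof}

\section{Finiteness of chain recurrence classes}\label{S7}

\begin{prop}\label{aper}
Let $X$ be star, and suppose that the class $\cC$ of a singularity $\sigma$ carries no regular ergodic measure. Then there are fields arbitrarily close to $X$ for which the class of $\sigma$ is trivial.
\end{prop}
\begin{proof}
We may assume that $\cC$ is nontrivial and, reversing time if necessary, that $\sv(\sigma)>0$. Then $\cC\subset P_i$ for some $i$, and we use the constants of Section~\ref{S4}. We show that there are few orbits near $\cC$, while a suitable parameter separates them quickly.

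\smallskip
\emph{Step 1: counting.} Map $M^*$ into the compact space $(TM\setminus0)/(v\sim2v)$ by $x\mapsto[X(x)]$. Let $\widetilde\cC$ be the part of the closure of the image that lies over $\cC$. Every ergodic measure of the tangent flow on $\widetilde\cC$ lives over a singularity. There, a recurrent vector lies in a sum of eigenspaces with a common real part. On the quotient of such a space the flow is isometric for a suitable metric. By the variational principle, $\widetilde\cC$ has zero topological entropy.

Given $\delta>0$, choose $T_1$ and a cover of $\widetilde\cC$ by at most $e^{\eta T_1}$ open sets whose images have diameter less than $\delta$ throughout $[0,T_1]$. Consider arcs of duration $t$, of fields in a sufficiently small $\cU_\eps$, which stay sufficiently near $\cC$ and start in a fixed compact subset of $M^*$. Record the cell of the initial point, and a member of the cover at each multiple of $T_1$. There are $O(e^{\eta t})$ possible \emph{records}.

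Along two arcs with the same record, the classes $[X]$ remain $O(\delta)$-close. The ratio of the speeds $|X|$ starts near $1$ and is continuous, so it stays $1+O(\delta)$. Since the zeros of $X$ are nondegenerate, the arcs remain $O(\delta)$-close for $d_*$.

\smallskip
\emph{Step 2: a family of perturbations.} Rescale $B_N(\sigma)$ to the unit box, for a large fixed $N$. Let $\mathbf e$ be an eigenvector for $\lambda_s$. Let $\chi_0\ge0$ be a nonzero smooth function supported in $(1/2,3/4)$. Let $\chi_1$ be a cutoff with values in $[0,1]$, equal to $1$ near $W^u_{loc}(\sigma)\cap\{1/2\le|x^u|\le3/4\}$ and supported in a thin neighborhood of this set. Put
$$Z=\chi_0(|x^u|)\chi_1(x)\mathbf e,\qquad X_p=X+pZ,\qquad 0\le p\le p_0 .$$
We choose $\chi_1$ below, and $p_0$ last.

The sphere $S=W^u_{loc}(\sigma)\cap\{|x^u|=1/4\}$ lies in the unstable manifold for every $p$. For $x\in S$, let $\Theta(x,p)$ be the point where its $X_p$-orbit first reaches $|x^u|=7/8$. For small $p_0$, $\Theta$ is the restriction of a $C^1$ map independent of $\chi_1$. For the linear field, $\partial_p\Theta(x,0)$ is a positive multiple of $\mathbf e$. Thus $D\Theta(x,0)$ induces an isomorphism from $T_xS\times\RR$ onto $E^c_\sigma/L=F$, where $L$ is the flow direction.

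For large $N$ it follows that $\Theta$ is an embedding with the following property. If $\Theta(x,p)$ and $\Theta(x',p')$ are close enough, the orbit of the second crosses the section at the first in a vector $v_0$ satisfying
\begin{equation}\label{init}
|v_0^E|\le|v_0^F|,\qquad |v_0^F|\ge c_0|p-p'|,
\end{equation}
where $c_0>0$ does not depend on $\chi_1$. Fix $\delta$ in Step 1 small enough for \eqref{init} and \eqref{local} to apply.

\smallskip
\emph{Step 3: separation.} Suppose that the class of $\sigma$ is nontrivial for all $p\in[0,p_0]$. It then contains a point $y_p\in\Theta(S,p)$. For small $p_0$, the orbit of $y_p$ stays near $\cC$ by upper semicontinuity of classes, and lies in $\cO$ by Lemma~\ref{cone}. An orbit entering the thin support of $Z$ has just spent a long time near $\sigma$. So, given $t_*$, we can choose $\chi_1$ such that the forward orbit of $y_p$ misses this support until time $t_*$.

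Suppose that the arcs of duration $t$ from $y_p$ and $y_{p'}$ have the same record. Sample the first with steps $\tau$, starting at $t_0=0$. Let $v_n$ be the crossings of the second with the sections. Then $v_{n+1}=G_n(v_n)$, where $G_n$ is the holonomy of $X_{p'}$. We have $G_n(0)=0$ if $t_{n+1}<t_*$, and always $|G_n(0)|\le C|p-p'|$. Here $C$ is independent of $\chi_1$, because $|Z|\le C|X|$ and the fields lie in $\cU_\eps$.

By \eqref{local}, there is $C_2$ such that $|v_n^E|\le|v_n^F|$ implies
$$|v_{n+1}^E|\le|v_{n+1}^F|\quad\text{and}\quad|v_{n+1}^F|\ge e^{b_{n+1}-b_n}|v_n^F|,$$
provided that $G_n(0)=0$ or $|v_n^F|\ge C_2|p-p'|$. By \eqref{bgrow}, $b_n\ge4\eta t_n-U_{i+1}(y_p)$, and the last term is bounded independently of $\chi_1$. Choose $t_*$ so that $c_0e^{b_n}\ge C_2$ whenever $t_{n+1}\ge t_*$. Induction from \eqref{init} gives $|v_n^F|\ge c_0e^{b_n}|p-p'|$ along the whole arc. The $v_n$ are bounded, so $|p-p'|=O(e^{-4\eta t})$.

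Thus $[0,p_0]$ is covered by $O(e^{\eta t})$ sets of diameter $O(e^{-4\eta t})$, which is impossible for large $t$. Since $p_0$ may be arbitrarily small, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Work in an open set of star fields on which the singularities have continuations. For each singularity, triviality of its class is an open condition, by upper semicontinuity of classes and local maximality of the singularity. Remove the boundaries of these finitely many open sets. By Proposition~\ref{aper}, on the remaining open and dense set every nontrivial class carries a regular ergodic measure.

By \cite[Theorem A]{PYY}, for a generic star field a nontrivial class either carries no regular ergodic measure, or contains a periodic orbit and is isolated. Trivial classes are isolated as well. Generically, then, all classes are isolated, and compactness of the chain recurrent set shows that there are finitely many.
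\end{proof}

\end{document}
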